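# Efficient Homophily Estimation with an Unknown, Nonseparable Link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study dyadic network formation in which the linking probability is an unknown monotone function of two fixed effects and a homophily index. The model nests transferable utility (TU) and nontransferable utility (NTU) with unknown shock distributions. Earlier work gives only consistency, and only in dense networks. We construct a polynomial-time estimator of the homophily coefficients that is asymptotically normal, is free of incidental parameter bias, and attains the semiparametric efficiency bound. Its rate is the square root of the number of links. The result holds when the average degree is at least $n^\kappa$, for any $\kappa>0$, and the link has a sufficiently large multiple of $1/\kappa$ derivatives. A minimax lower bound shows that this order of smoothness is necessary. The efficient information is nonsingular exactly when the ordinary single-index rank condition holds. We also give a consistent estimator for bounded degrees and a distribution-free test that separates TU from NTU.

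## 1 Introduction

Homophily coefficients measure how strongly similar agents tend to link. Sociability is unobserved and correlated with observed traits, so credible estimates allow one fixed effect per agent. Li, Shi, and Zheng (2024, henceforth LSZ) show that the Cramér–Rao bound can then be attained in a dense network, provided the link function is known. Their user must choose a shock distribution and decide whether utility is transferable. If either choice is wrong, the estimator converges to a pseudo-true value. This paper shows that efficient inference requires neither choice, and does not require a dense network.

The obstacle is nonseparability. Under TU, the fixed effects and covariates enter one additive index. Under bilateral consent they do not, and a model covering both regimes contains an unknown function of three arguments, two of them latent. The fixed effects cannot be differenced out, and they are defined only up to an unknown monotone transformation. Their estimation also creates a bias that exceeds the standard error once the network is sparse.

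Our estimator has three modules. The first labels each agent by her probability of linking with an identical agent. This removes the unknown transformation and yields a preliminary fit without nonconvex optimization. The second refines the fit by Newton steps. The third removes the bias by evaluating each term of a Taylor expansion at independent replicas of the nuisance estimate.

There are three main results. First, the unknown link and the fixed effects reduce the information by at most a constant factor, relative to a single-index model without heterogeneity (Theorem 2). Second, our estimator attains the efficiency bound, with uniformly valid standard errors, at every polynomial rate of degree growth (Theorem 3). Third, polynomial growth is necessary. With $s$ derivatives and degrees of order $n^\kappa$, the parametric rate is impossible if $s<1+1/\kappa$ (Theorem 4).

**Literature Review.** Graham (2017) develops inference for the TU logit model, and LSZ cover known smooth links under both regimes. Chen and Wu (2026) difference out the fixed effects in the NTU logit model and allow sparse networks. Marshall (2026) studies transferability without fixed effects. For additive models with an unknown shock distribution, Candelaria (2020) and Qu et al. (2025) give estimators and limit theory. Gao (2020) studies nonparametric identification. Zeleneev (2026) and Freeman and Kristensen (2026) allow richer heterogeneity, but their estimation theory keeps it separable from the covariate index.

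The closest paper is Gao, Li, and Xu (2023), who introduce the model studied here. Under weaker regularity conditions than ours, they prove identification and consistency in dense networks by logical differencing. To our knowledge, no limit distribution or efficiency bound has been available for their model.

Several of our tools have precedents.

- Sorting agents by degree follows Chan and Airoldi (2014). Comparisons among observably identical agents appear in Gao (2020).
- The matching step adapts Ahn et al. (2018).
- Evaluating Taylor terms at independent estimates is the device of Robins et al. (2008) and Koltchinskii and Li (2023). Bonhomme et al. (2026) develop related higher-order corrections for moment-condition models.
- The lower bound uses moment matching as in Lepski, Nemirovski, and Spokoiny (1999).
- The bounded-degree result uses subgraph moments as in Bickel, Chen, and Levina (2011).

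**Organization.** Section 2 gives the model and the estimator, Section 3 the theory, and Section 4 two extensions. Section 5 concludes. All proofs are in the appendices.

**Notation.** There are $n$ agents and $N=\binom n2$ dyads. We write $|\cdot|$ for the Euclidean norm, $\partial_k$ for the derivative in the $k$th argument, and $\preceq$ for the semidefinite order. A function of $(a,a',t)$ is *symmetric* if it is symmetric in $(a,a')$. Positive constants $c,C$ depend only on the constants in the assumptions. The abbreviation w.p.a.1 means with probability tending to one.

## 2 Model and Computation

Agent $i$ has type $Z_i=(\alpha_i,X_i)$. The fixed effect $\alpha_i$ is an unobserved scalar. The characteristics $X_i=(V_i,G_i)\in[0,1]^d\times\mathcal G$ are observed, with $d\ge1$ and $\mathcal G$ a finite set of groups. A known function gives the dyadic covariates $W_{ij}=w(X_i,X_j)\in\mathbb R^K$, where $K\ge2$. Undirected links satisfy
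$$
\Pr(Y_{ij}=1\mid Z_1,\dots,Z_n)=\rho\,p(S_{ij}),\qquad S_{ij}=(\alpha_i,\alpha_j,T_{ij}),\qquad T_{ij}=W_{ij}^\top\beta_0. \tag{1}
$$
Both the symmetric function $p$ and the sparsity level $\rho=\rho_n$ are unknown. Degrees are of order $D:=n\rho$.

The scale of $\beta_0$ is not identified. We therefore set $\beta_0=\beta(\theta_0)$, where $\beta(\theta)=(1,\theta^\top)^\top$, and write $U_{ij}$ for the last $K-1$ coordinates of $W_{ij}$.

**Remark 1.** Up to the units of $a$ and $t$, the leading examples are
$$
p(a,a',t)=F(a+a'+t)\quad\text{(TU)},\qquad p(a,a',t)=F(a+t)F(a'+t)\quad\text{(NTU)}.
$$
Model (1) also allows correlated shocks within a pair, partial transfers, and nonlinear utilities.

Homophily covariates vanish between identical agents. We may therefore relabel the fixed effect as the probability of a link between two identical agents. The link function then equals $a$ at $(a,a,0)$. The estimator imposes this normalization.

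**Tuning and folds.** Fix $\kappa\in(0,1]$ such that $D\ge n^\kappa$, and set
$$
b=1/\lceil n^{\kappa/(2d+5)}\rceil,\qquad q=(d+1)(d+4),\qquad J=\lfloor b^{-1/(4q)}\rfloor,\qquad m=\lceil2/\kappa\rceil .
$$
Take a complete $m$-ary tree with leaves at level $1$ and root $o$ at level $m$. Create one fold for each vertex, and two preliminary folds. Assign each dyad independently to fold $f$ with probability $\tau_f$. The root has $\tau_o=1-1/\log n$, and all other folds have a common probability $\tau$. When $\kappa=1$ there are five folds.

A *fit* is a triple $(\tilde\alpha,\tilde p,\tilde\theta)$. Here $\tilde\alpha\in\mathbb R^n$, $\tilde\theta\in\mathbb R^{K-1}$, and $\tilde p$ is a symmetric polynomial of total degree at most $J$ with $\tilde p(a,a,0)\equiv a$. Write $\tilde S_{ij}=(\tilde\alpha_i,\tilde\alpha_j,W_{ij}^\top\beta(\tilde\theta))$.

**Module 1 (Blocks).** Use only links in the first preliminary fold.

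1. Within each group, cut $[0,1]^d$ into cubes of side $b$. Sort the agents in each cube by degree, and split them into $1/b$ consecutive blocks whose sizes differ by at most one.
2. Let $\tilde P_{ij}$ be the number of links between the blocks of $i$ and $j$, divided by $\tau$ times the number of all dyads between them. Let $\tilde\alpha_i$ be the same quantity within the block of $i$.
3. Call dyads $(i,j)$ and $(k,l)$ *matched* if $(\tilde\alpha_i,\tilde\alpha_j,\tilde P_{ij})$ and $(\tilde\alpha_k,\tilde\alpha_l,\tilde P_{kl})$ differ by at most $b\log n\cdot\max_r\tilde\alpha_r$ in each coordinate. Choose $\tilde\theta$ to minimize the maximum of $|(W_{ij}-W_{kl})^\top\beta(\theta)|$ over matched dyads.
4. Choose $\tilde p$ to minimize $\max_{i\ne j}|\tilde p(\tilde S_{ij})-\tilde P_{ij}|$.

An increment to a fit is an element $\xi=(a,h,u)$ of $\Xi=\mathbb R^n\times\mathcal H\times\mathbb R^{K-1}$. The space $\mathcal H$ consists of symmetric polynomials of degree at most $J$ that vanish at all points $(a,a,0)$. With $\xi^{ij}=(a_i,a_j,U_{ij}^\top u)$, the updated probabilities are
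$$
\Phi(\xi)_{ij}=(\tilde p+h)(\tilde S_{ij}+\xi^{ij}).
$$
They have the finite expansion $\Phi(\xi)=\Phi(0)+\sum_{k\ge1}Q_k(\xi,\dots,\xi)$, with multilinear terms
$$
Q_k(\xi_1,\dots,\xi_k)_{ij}=\frac{\nabla^k\tilde p(\tilde S_{ij})[\xi_1^{ij},\dots,\xi_k^{ij}]}{k!}+\frac{\nabla^{k-1}h_1(\tilde S_{ij})[\xi_2^{ij},\dots,\xi_k^{ij}]}{(k-1)!}.
$$
Put $L=Q_1$ and $R(\xi_1,\dots,\xi_m)=\sum_{k=2}^mQ_k(\xi_1,\dots,\xi_k)$. For a dyadic array $y$, define the weighted least squares coefficient on fold $f$ by
$$
\Lambda_fy=\arg\min_{\xi\in\Xi}\sum_{ij\in f}\frac{\{y_{ij}-(L\xi)_{ij}\}^2}{\Phi(0)_{ij}\{1-\Phi(0)_{ij}\}}. \tag{2}
$$

**Module 2 (Newton steps).** At the fit from Module 1, start from $\xi=0$ and repeat $\xi\leftarrow\xi+\Lambda_f\{Y-\Phi(\xi)\}$ for $\lceil\log n\rceil$ steps, where $f$ is the second preliminary fold. Add the result to the fit.

**Module 3 (Replicas).** Recompute $\Phi,L,R,\Lambda_f$ at the new fit. At each leaf $f$, set $\hat\xi_f=\Lambda_f\{Y-\Phi(0)\}$. At a vertex $f$ with children $f_1,\dots,f_m$, set
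$$
\hat\xi_f=\Lambda_f\{Y-\Phi(0)-R(\hat\xi_{f_1},\dots,\hat\xi_{f_m})\}. \tag{3}
$$
The estimator $\hat\theta$ is $\tilde\theta$ plus the $u$-component of $\hat\xi_o$. Its variance estimate $\hat{\mathrm V}$ is the $u$-block of the inverse Gram matrix of (2) at the root.

The children in (3) are independent given the fit and the types. Hence the mean of $R$ is $R$ evaluated at their means, and their variances create no bias. Each level of the tree removes a further order of bias.

The procedure solves two linear programs and $O(\log n)$ least squares problems. Ties are broken by any fixed rule. If a step is undefined, set $\hat\theta=0$ and $\hat{\mathrm V}=\mathrm{Id}$.

## 3 Large Sample Theory

Fix $d$, $K$, $\mathcal G$, an integer $s\ge1$, a constant $M$, and a compact interval $\mathbb I$. Unless stated otherwise, the model may change with $n$, so the conclusions are uniform over the following assumptions.

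**Assumption 1 (Sampling).** The types are i.i.d., with a density between $1/M$ and $M$ on $[0,1]\times[0,1]^d\times\mathcal G$. Given the types, links are independent and follow (1), with $\rho p\le1-1/M$.

The density need not be continuous. Within these bounds, the dependence between $\alpha_i$ and $X_i$ is unrestricted.

**Assumption 2 (Link).** The support $\mathbb T$ of $T_{12}$ lies in the interior of $\mathbb I$. On $[0,1]^2\times\mathbb I$, the function $p$ is symmetric and has continuous derivatives of orders $0,\dots,s$ bounded by $M$. Each of $p$, $\partial_1p$, and $|\partial_3p|$ is at least $1/M$.

Logit and probit links satisfy this for every $s$, under TU and NTU. So do logit models made sparse by a drifting intercept.

**Assumption 3 (Homophily covariates).** The function $w$ is symmetric, bounded by $M$, and $M$-Lipschitz in the continuous characteristics. Within groups, $w((v,g),(v',g))=w_0(v-v')$ for a function $w_0$ with $w_0(0)=0$. Moreover, $|\theta_0|\le M$, and each connected component of $\mathbb T$ has length at least $1/M$.

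Absolute differences, squared differences, geographic distance, and indicators of different groups all have this form.

**Assumption 4 (Rank).** The smallest eigenvalue of $\Sigma:=\mathbb E\operatorname{Var}(U_{12}\mid T_{12})$ is at least $1/M$.

This is the usual single-index condition. For instance, $\Sigma$ is nonsingular if $W_{12}$ has a density. It is also nonsingular if $d=1$, there are at least two groups, $W_{ij}=(|V_i-V_j|,\mathbf 1\{G_i\ne G_j\})^\top$, and $|\theta_0|<1$. No regressor needs large support.

**Assumption 5 (Degrees and smoothness).** For a fixed $\kappa\in(0,1]$, we have $D\ge n^\kappa$ and $s\ge C_d/\kappa$, where $C_d=12q(2d+5)$.

An infinitely differentiable link is thus allowed at every $\kappa>0$. Compared with LSZ, we need more smoothness, a common support for the fixed effects, and covariates of homophily type. In exchange, $p$ is unknown and the network may be sparse.

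Except in Theorems 4 and 5, we relabel $\alpha_i$ as $p(\alpha_i,\alpha_i,0)$. Its support becomes an interval $\mathbb A\subset[1/M,M]$ of length at least $2/M$, and $p(a,a,0)=a$. The assumptions continue to hold with a larger $M$. Let $\mathbb S=\mathbb A^2\times\mathbb T$.

We also report fits in units of $\rho$. That is, we divide $Y$, $\tilde P$, and $\tilde\alpha$ by $\rho$, and replace $\tilde p$ by $\rho^{-1}\tilde p(\rho a,\rho a',t)$. All three modules are equivariant under this change, with the weights in (2) becoming proportional to $1/\{\tilde p(1-\rho\tilde p)\}$.

### 3.1 The preliminary fit

**Theorem 1.** *Under Assumptions 1–5, the fit returned by Module 2 satisfies, w.p.a.1,*
$$
\max_i|\tilde\alpha_i-\alpha_i|+\sup_{\mathbb S}|\tilde p-p|+|\tilde\theta-\theta_0|\le Cn^{\kappa/14}D^{-1/2}.
$$

Thus the link and all the fixed effects are recovered uniformly. A one-step correction is not enough for inference, however. Squared errors in the fixed effects are at best of order $1/D$, while the target standard error is of order $(nD)^{-1/2}$.

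### 3.2 The information bound

Let $\omega=1/\{p(1-\rho p)\}$, with $p$ and its derivatives evaluated at $S_{12}$. Give functions of $(Z_1,Z_2)$ the inner product $\mathbb E[\omega fg]$. The nuisance tangent space $\mathcal T$ is the closure of the set of functions
$$
h(S_{12})+\partial_1p\cdot a(Z_1)+\partial_2p\cdot a(Z_2),
$$
where $h$ is symmetric and $h,a$ are square integrable. Let $\psi$ be the residual from projecting $\partial_3p\cdot U_{12}$ on $\mathcal T$. The efficient information is $\mathrm I=\mathbb E[\omega\psi\psi^\top]$.

**Theorem 2.** *Under Assumptions 1–3, $c\,\Sigma\preceq\mathrm I\preceq C\,\Sigma$.*

The proof compares two agents with the same fixed effect through a partner located midway between them. Both pairs have the same covariates, so the unknown link cancels. The theorem shows that the rank condition is necessary and sufficient for nonsingular information.

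### 3.3 The replica estimator

To define efficiency, take $(K-1)$-vectors $h$ of symmetric polynomials and $a$ of smooth functions that vanish near the endpoints of $\mathbb A$. Consider the local submodels
$$
\theta_0+t,\qquad p+t^\top h,\qquad \alpha_i+t^\top a(Z_i),\qquad\text{with }t=u/\sqrt{N\rho}. \tag{4}
$$
Each is again a model of the form (1). An estimator $\check\theta$ is *regular* if $\sqrt{N\rho}(\check\theta-\theta_0-t)$ has the same limit law for all $u,h,a$.

**Theorem 3.** *Let Assumptions 1–5 hold.*

*(a) We have $\hat{\mathrm V}^{-1/2}(\hat\theta-\theta_0)\stackrel d\to\mathcal N(0,\mathrm{Id})$ and $N\rho\hat{\mathrm V}\preceq\mathrm I^{-1}+o_p(1)$.*

*(b) Suppose that only $\rho$ varies with $n$, and that it converges, possibly to zero. Let $\mathrm I_0=\lim\mathrm I$. Then $N\rho\hat{\mathrm V}\stackrel p\to\mathrm I_0^{-1}$, and*
$$
\sqrt{N\rho}\,(\hat\theta-\theta_0)=\frac{\mathrm I_0^{-1}}{\sqrt{N\rho}}\sum_{i<j}\omega_{ij}\psi_{ij}\{Y_{ij}-\rho p(S_{ij})\}+o_p(1)\stackrel d\to\mathcal N(0,\mathrm I_0^{-1}).
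$$

*(c) In the setting of (b), $\hat\theta$ is regular. The limit law of every regular estimator has second-moment matrix at least $\mathrm I_0^{-1}$.*

This is our main result. The ordinary weighted least squares standard errors from the root regression are valid under TU and NTU, in dense and sparse networks. The researcher need not know the link or the regime, and needs only a lower bound $\kappa$ on the growth exponent of the degrees.

### 3.4 Polynomial degree growth is necessary

**Theorem 4.** *Take $d=1$, $\mathcal G=\{-1,1\}$, $W_{ij}=(|V_i-V_j|,\mathbf 1\{G_i\ne G_j\})^\top$, $\mathbb I=[-1,2]$, and a sufficiently large $M$. Suppose that $\rho\le1/10$, $1\le D\le n^\kappa$, and $s<1+1/\kappa$. Then, for some $\epsilon>0$,*
$$
\liminf_{n\to\infty}\ \inf_{\check\theta}\ \sup\ \Pr\big(\sqrt{N\rho}\,|\check\theta-\theta_0|\ge n^\epsilon\big)\ge\tfrac12 .
$$
*The infimum is over all estimators, and the supremum is over models satisfying Assumptions 1–4.*

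Theorems 3 and 4 show that the smoothness required at degree $n^\kappa$ is of exact order $1/\kappa$. They do not determine the constant. Our $C_d$ is large, and we have not optimized it.

## 4 Extensions

**Bounded degrees.** When degrees are bounded, no individual fixed effect can be estimated consistently. The homophily coefficients still can.

**Theorem 5.** *Let Assumptions 1–4 hold with $s\ge2$. Suppose that only $\rho$ varies with $n$ and that $\liminf D>0$. Then the minimum distance estimator in Appendix C.5 is consistent for $\theta_0$.*

**Testing the regime.** LSZ choose between TU and NTU on institutional grounds. The data can also inform this choice. Using the fit from Module 2, define the scale-free statistic
$$
\mathcal K_n=\max_{i\ne j}\big|\tilde\alpha_i\tilde\alpha_j\,\partial_1\partial_2\log\tilde p(\tilde S_{ij})\big|.
$$

**Corollary 1.** *Let Assumptions 1–5 hold, with only $\rho$ varying. In the NTU model of Remark 1, $\Pr(\mathcal K_n>1/\log n)\to0$. In the TU model this probability tends to one, unless $(\log F)''$ vanishes at every attainable value of the surplus index.*

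The exception cannot be dropped, because an exponential $F$ gives the TU probability the NTU product form.

## 5 Conclusion

Homophily can be estimated efficiently with nonseparable fixed effects, an unknown link, and any polynomial rate of degree growth. Two questions remain. One is whether efficiency is attainable for all $s>1+1/\kappa$. The other is finite-sample performance: our tuning constants are chosen for the proofs, and we report no simulations.

# Appendix

## A Notation and Definitions

Write $x\lesssim y$ for $x\le C(\log n)^Cy$. Let $\Gamma=b^{-1/4}$. Since $q\ge10$, the tuning choices and Assumption 5 give
$$
J^{10}\le J^q\le\Gamma\le Cn^{\kappa/28},\qquad J^{4-s}\le Cn^{-2},\qquad n^\kappa\le D\le Cn. \tag{A.1}
$$
Let $\varepsilon_{ij}=Y_{ij}/\rho-p(S_{ij})$. Its variance given the types is $1/(\rho\omega_{ij})$. Let $\tilde\omega_{ij}$ be $1/\{\tilde p(1-\rho\tilde p)\}$ evaluated at $\tilde S_{ij}$.

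**Norms.** Put $\|h\|=\sup_{\mathbb S}|h|$ and $|a|_2^2=n^{-1}\sum_ia_i^2$. For $\xi=(a,h,u)$, let
$$
|\xi|_\infty=\max_i|a_i|+\|h\|+|u|,\qquad |\xi|_2=|a|_2+\|h\|+|u|,\qquad |\xi|_{ij}=|a_i|+|a_j|+\|h\|+|u|.
$$
For dyadic arrays, let
$$
\|y\|_\infty=\max|y_{ij}|,\qquad \|y\|_N^2=N^{-1}\sum_{i<j}y_{ij}^2,\qquad \|y\|_f^2=(N\tau_f)^{-1}\sum_{ij\in f}y_{ij}^2 .
$$

**Polynomials.** Markov's inequality states that a polynomial $h$ of degree $J$ on an interval of length $\ell$ satisfies $\sup|h'|\le2J^2\ell^{-1}\sup|h|$. Apply it repeatedly on each box that makes up $\mathbb S$, and then use Taylor's formula. For $h$ of degree at most $J$ and $x$ within distance $J^{-2}$ of $\mathbb S$, this gives
$$
|\partial^\iota h(x)|\le C(CJ^2)^{|\iota|}\|h\|, \tag{A.2}
$$
with $C$ independent of the multi-index $\iota$.

Jackson's theorem gives a polynomial of degree at most $J$ within $CJ^{-s}$ of $p$ on $\mathbb A^2\times\mathbb I$. Symmetrize it, let $e(a)$ be its error at $(a,a,0)$, and subtract $\{e(a)+e(a')\}/2$. The result $p^J$ has the same order of accuracy and satisfies $p^J(a,a,0)=a$. Applying Markov's inequality to $p^{2J}-p^J,\ p^{4J}-p^{2J},\dots$ and summing yields
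$$
\|\partial^\iota(p^J-p)\|\le CJ^{4-s}\le Cn^{-2},\qquad|\iota|\le2. \tag{A.3}
$$

**Admissible fits.** The error of a fit is $\xi_0=(\alpha-\tilde\alpha,\ p^J-\tilde p,\ \theta_0-\tilde\theta)\in\Xi$, so that $\Phi(\xi_0)_{ij}=p^J(S_{ij})$. Call the fit *admissible* if $|\xi_0|_\infty\le\Gamma^{-3}$. Define the true linearization by $(L^0\xi)_{ij}=h(S_{ij})+\nabla p(S_{ij})^\top\xi^{ij}$. For admissible fits, (A.2) and (A.3) imply
$$
|\partial^\iota\tilde p(\tilde S_{ij})-\partial^\iota p(S_{ij})|\le CJ^{2|\iota|+2}(|\xi_0|_\infty+n^{-2}),\qquad|\iota|\le2, \tag{A.4}
$$
$$
|(L\xi-L^0\xi)_{ij}|\le CJ^4(|\xi_0|_\infty+n^{-2})\,|\xi|_{ij}, \tag{A.5}
$$
$$
|Q_k(\xi_1,\dots,\xi_k)_{ij}|\le C(CJ^2)^k\prod_{l\le k}|\xi_l|_{ij}. \tag{A.6}
$$
In particular, $\nabla\tilde p(\tilde S_{ij})$ is bounded, and $\tilde\omega_{ij}$ and $\partial_1\tilde p(\tilde S_{ij})$ lie in $[c,C]$.

## B Supporting Lemmas

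**Lemma 1 (Triangles).** *Suppose that $r_{ij}=c_{ij}a_i+c_{ji}a_j$ for the three pairs in $\{1,2,3\}$, with all $c_{ij}\in[1/M,M]$. Then $\sum a_i^2\le C\sum r_{ij}^2$.*

*Proof.* The system has bounded coefficients and determinant $c_{12}c_{23}c_{31}+c_{21}c_{32}c_{13}\ge2M^{-3}$. ∎

**Lemma 2 (Equal indices).** *Under Assumption 4, for every $u$ there are two pairs of characteristics that have the same index and whose covariates satisfy $|(U-U^*)^\top u|\ge c|u|$.*

*Proof.* Draw $T$, and then draw two pairs independently given $T$. Then $\mathbb E\{(U-U^*)^\top u\}^2=2u^\top\Sigma u$. ∎

The remaining lemmas use Assumptions 1–5.

**Lemma 3 (Counts).** *Within each group, cut every continuous coordinate of $Z$ into $1/b$ equal parts. W.p.a.1, each resulting cell contains between $cnb^{d+1}$ and $Cnb^{d+1}$ agents, and each agent belongs to between $n\tau_f/2$ and $2n\tau_f$ dyads of each fold $f$. On this event, the array $(|\xi|_{ij})$ has $\|\cdot\|_f$-norm at most $C|\xi|_2$.*

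*Proof.* There are $O(n)$ binomial counts, each with mean at least $c\sqrt n$. Apply Chernoff's inequality and a union bound. The last claim follows from the upper bound on the number of dyads per agent. ∎

**Lemma 4 (Stability).** *W.p.a.1, $|\xi|_2\le C\Gamma\|L\xi\|_f$ for all admissible fits, all folds $f$, and all $\xi\in\Xi$. The event depends only on the types and the fold assignment.*

*Proof.* Work on the event of Lemma 3. We first treat $r=L^0\xi$ on all dyads. Let $\lambda=\|h\|+|u|$, and define
$$
\zeta(z,z')=h(S)+\partial_3p(S)\,U^\top u,
$$
where $S$ and $U$ belong to the pair of types $(z,z')$. Then
$$
r_{ij}-\zeta_{ij}=\partial_1p(S_{ij})a_i+\partial_1p(S_{ji})a_j .
$$
By (A.2), $\zeta$ is $CJ^2\lambda$-Lipschitz in the continuous coordinates. The normalization gives $\zeta(z,z)=0$.

Evaluate $\zeta$ at the two pairs from Lemma 2, with the same fixed effects. This gives $|u|\le C\sup|\zeta|$, and hence $\lambda\le C\sup|\zeta|$. Therefore $|\zeta|\ge c\lambda$ on a product of two balls of radius $cJ^{-2}$. Each ball contains at least $cnJ^{-2(d+1)}$ agents, so
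$$
cJ^{-2(d+1)}\lambda\le\|\zeta\|_N\le\|r\|_N+C|a|_2. \tag{B.1}
$$

Next, merge cells into boxes with sides between $\eta$ and $C\eta$, where $\eta=c_0J^{-2(d+2)}\gg b$. For two agents in the same box, $|\zeta_{ij}|\le CJ^2\eta\lambda$. Average Lemma 1 over the triples in a box $B$, which contains $n_B\ge cn\eta^{d+1}$ agents:
$$
\sum_{i\in B}a_i^2\le\frac C{n_B}\sum_{\{i,j\}\subset B}(r_{ij}-\zeta_{ij})^2 .
$$
Summing over boxes gives
$$
|a|_2\le C\eta^{-(d+1)/2}\|r\|_N+CJ^2\eta\lambda .
$$
Insert this in (B.1), and take $c_0$ small enough to absorb the last term. Since $2(d+1)+(d+1)(d+2)=q$, we obtain
$$
|\xi|_2\le CJ^q\|L^0\xi\|_N\le C\Gamma\|L^0\xi\|_N .
$$

We pass to a fold by the matrix Chernoff inequality (Tropp, 2012, Theorem 1.1). Suppose independent positive semidefinite $k\times k$ matrices have norms at most $\Delta$ and means summing to the identity. The inequality states that the smallest eigenvalue of their sum is below $1/2$ with probability at most $ke^{-1/(8\Delta)}$.

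Condition on the types, and use coordinates that are orthonormal for $\|L^0\cdot\|_N$. We have $(L^0\xi)_{ij}^2\le Cn|\xi|_2^2\le Cn\Gamma^2\|L^0\xi\|_N^2$. Thus $\Delta\le C\Gamma^2/(n\tau_f)$, while $k=\dim\Xi\le2n$. W.p.a.1, $\|L^0\xi\|_f^2\ge\frac12\|L^0\xi\|_N^2$ for all $\xi$ and $f$.

Finally, (A.5) gives $\|L\xi-L^0\xi\|_f\le C\Gamma^{-2}|\xi|_2$, which can be absorbed. ∎

In the next lemma, the fit is admissible and does not use the links of fold $f$. Moments are conditional on the types, the fold assignment, and the links used by the fit.

**Lemma 5 (Least squares).** *On the events of Lemmas 3 and 4, $\Lambda_fL$ is the identity, and:*

*(a) $|\Lambda_fy|_2\le C\Gamma\|y\|_f$ and $|\Lambda_fy|_\infty\lesssim\Gamma\|y\|_\infty$;*

*(b) $\mathbb E|\Lambda_f\varepsilon|_\infty^2\lesssim\Gamma^2/D$;*

*(c) $\operatorname{Var}\ell(\Lambda_f\varepsilon)\lesssim\Gamma^2/(N\rho)$ for every linear functional $\ell$ with $|\ell(\xi)|\le|\xi|_2$.*

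*Proof.* The map $L\Lambda_f$ is an orthogonal projection for weights in $[c,C]$. Lemma 4 therefore gives the identity and the first bound in (a). For $\xi=\Lambda_fy$, the normal equation for $a_i$ and the Cauchy–Schwarz inequality give
$$
|a_i|\le\frac C{n\tau_f}\Big|\sum_{j:\,ij\in f}\tilde\omega_{ij}\,\partial_1\tilde p(\tilde S_{ij})\,y_{ij}\Big|+C\tau_f^{-1/2}|\xi|_2. \tag{B.2}
$$
This proves the second bound in (a).

The projection has rank at most $2n$, so $\mathbb E\|L\Lambda_f\varepsilon\|_f^2\le Cn/(N\tau_f\rho)$. By Lemma 4, $\mathbb E|\Lambda_f\varepsilon|_2^2\lesssim\Gamma^2/D$. For $y=\varepsilon$, Bernstein's inequality shows that the maximum over $i$ of the first term in (B.2) has second moment $\lesssim1/D$. This proves (b).

By (a), $\ell(\Lambda_fy)=\sum_{ij\in f}c_{ij}y_{ij}$ with $\sum c_{ij}^2\le C\Gamma^2/(N\tau_f)$. This proves (c). ∎

## C Proofs

### C.1 Proof of Theorem 1

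*Blocks.* Let $\mu(z)=\mathbb E[p(S_{12})\mid Z_1=z]$. This function has slope at least $1/M$ in $\alpha$ and is Lipschitz in $v$. Given $Z_i$, the first-fold degree of $i$ is binomial with mean $(n-1)\tau\rho\mu(Z_i)$. The quantity $\tau Db^2$ grows polynomially. So w.p.a.1 every degree, divided by $(n-1)\tau\rho$, is within $b$ of $\mu(Z_i)$.

Within a cube, $\alpha_j>\alpha_i+Cb$ therefore implies that $j$ has the larger degree. Suppose a block contains $i$ and $j$ with $\alpha_j-\alpha_i=Hb$. It then contains every agent of the cube whose effect lies in $(\alpha_i+Cb,\alpha_j-Cb)$. By Lemma 3, there are at least $c(H-C)nb^{d+1}$ such agents. Block sizes are of exact order $nb^{d+1}$, so $H\le C$. Every block thus has diameter at most $Cb$ in the type space.

Condition on the types, and fix two equal or disjoint sets of at least $cnb^{d+1}$ agents. By Bernstein's inequality, their normalized first-fold link density differs from its mean by more than $b$ with probability at most $2\exp(-cn\tau Db^{2d+4})$. Since $\tau Db^{2d+4}\to\infty$, a union bound covers all of the at most $4^n$ pairs of sets. Hence, w.p.a.1,
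$$
\max_{i\ne j}|\tilde P_{ij}-p(S_{ij})|+\max_i|\tilde\alpha_i-\alpha_i|\le Cb .
$$
The bound on $\tilde\alpha_i$ uses $p(a,a,0)=a$.

*Index.* Because $|\partial_3p|\ge1/M$, matched dyads satisfy $|T_{ij}-T_{kl}|\le Cb\log n$. The definition of $\tilde\theta$ then gives
$$
|(U_{ij}-U_{kl})^\top(\tilde\theta-\theta_0)|\le Cb\log n
$$
for all matched dyads. Apply Lemma 2 with $u=\tilde\theta-\theta_0$, and attach one common fixed effect to its four characteristics. Lemma 3 supplies four distinct agents within $Cb$ of these types. Their two dyads are matched for large $n$. Thus $(c-Cb)|\tilde\theta-\theta_0|\le Cb\log n$.

*Link.* We now have $|\tilde S_{ij}-S_{ij}|\lesssim b$. The candidate $p^J$ attains a criterion value $\lesssim J^2b$ in the last step of Module 1. So $h=p^J-\tilde p$ satisfies $\max|h(\tilde S_{ij})|\lesssim J^2b$. Every point of $\mathbb S$ is within $Cb\log n$ of some $\tilde S_{ij}$. By (A.2),
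$$
\|h\|\le\max|h(\tilde S_{ij})|+CJ^2b\log n\,\|h\| .
$$
The error of the Module 1 fit therefore satisfies $|\xi_0|_\infty\lesssim J^2b=J^2\Gamma^{-4}$, and that fit is admissible.

*Newton steps.* Let $R_\infty(\xi)=\sum_{k\ge2}Q_k(\xi,\dots,\xi)$ and $e^0_{ij}=(p-p^J)(S_{ij})$. The iterates satisfy
$$
\xi^{(t+1)}-\xi_0=\Lambda_f(\varepsilon+e^0)+\Lambda_f\{R_\infty(\xi_0)-R_\infty(\xi^{(t)})\}.
$$
Set
$$
\delta=\Gamma^2D^{-1/2},
$$
which is $o(\Gamma^{-3})$ by (A.1). By Lemma 5, the first term has $|\cdot|_\infty$-norm at most $\delta/4$ w.p.a.1. On the ball $|\xi|_\infty\le2\Gamma^{-3}$, (A.6) and Lemma 5 show that $\Lambda_fR_\infty$ has Lipschitz constant $\lesssim J^4\Gamma^{-2}$. This is below $1/3$ for large $n$.

By induction the iterates stay in this ball, and the final error is at most $3\delta/8+1/n$. The error of the updated fit therefore satisfies, w.p.a.1,
$$
|\xi_0|_\infty\le\delta. \tag{C.1}
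$$
Together with (A.1) and (A.3), this proves the theorem. ∎

### C.2 Proof of Theorem 2

Let $\|\cdot\|_{L^2}$ be the norm under the uniform distribution on types. By Assumptions 1 and 2, it is equivalent to the norm defining $\mathrm I$. Fix $u$, and consider
$$
r=\partial_3p\cdot U^\top u+h(S)+\partial_1p\cdot a(Z_1)+\partial_2p\cdot a(Z_2).
$$
The choice $a=0$ and $h=-\partial_3p\cdot\mathbb E[U^\top u\mid T]$ proves the upper bound. For the lower bound, we show that $\|r\|_{L^2}^2\ge c\,u^\top\Sigma u$ for all $h$ and $a$.

Let $\bar v=(v_1+v_2)/2$. Symmetry of $w$ makes $w_0$ even. Hence the types $z_1=(\alpha,v_1,g)$ and $z_2=(\alpha,v_2,g)$ have the same covariates with the partner $z'=(\alpha',\bar v,g)$, and
$$
r(z_1,z')-r(z_2,z')=\partial_1p\cdot\{a(z_1)-a(z_2)\}.
$$
Square and integrate over $(\alpha,\alpha',v_1,v_2,g)$. The maps $(v_1,v_2)\mapsto(v_k,\bar v)$ are injective and have constant Jacobian. We obtain $\|a-\bar a\|_{L^2}\le C\|r\|_{L^2}$, where $\bar a(\alpha,g)$ is the average of $a$ over $v$. Replacing $a$ by $\bar a$ in $r$ gives a function $\bar r$ with $\|\bar r\|_{L^2}\le C\|r\|_{L^2}$.

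Fix a group $g_0$, and put $\Delta_g(\alpha)=\bar a(\alpha,g)-\bar a(\alpha,g_0)$. Moving both members of a pair from $g_0$ to $g$ leaves their covariates unchanged. It therefore changes $\bar r$ by
$$
\partial_1p\cdot\Delta_g(\alpha)+\partial_2p\cdot\Delta_g(\alpha').
$$
Apply Lemma 1 to three independent uniform draws of $(\alpha,v)$, and take expectations. This gives $\|\Delta_g\|_{L^2}\le C\|\bar r\|_{L^2}$.

Thus $a$ is within $C\|r\|_{L^2}$ of a function of $\alpha$ alone. Absorb the contribution of that function into $h$. For some $h^*$, we then have
$$
\|\partial_3p\cdot U^\top u+h^*(S)\|_{L^2}\le C\|r\|_{L^2}.
$$
For fixed $(\alpha,\alpha')$, the ratio $h^*/\partial_3p$ is a function of $T$ alone. The square of the left side is therefore at least $c\,u^\top\Sigma u$. ∎

### C.3 Proof of Theorem 3

**Step 1: the replicas.** Condition on the types, the fold assignment, and the links in the two preliminary folds. Work on the events of Lemmas 3 and 4 and of (C.1). By (A.3) and (A.6),
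$$
Y/\rho-\Phi(0)=L\xi_0+R_0+e+\varepsilon,\qquad\|e\|_\infty\le Cn^{-2}+C(J^2\delta)^{m+1},
$$
where $R_0=R(\xi_0,\dots,\xi_0)$ and $e$ is nonrandom. Let $\hat R_f$ be the correction in (3), and regard the leaves as having children equal to zero. Then
$$
\hat\xi_f-\xi_0=\Lambda_f\varepsilon+\Lambda_f(e+R_0-\hat R_f). \tag{C.2}
$$

Put $\chi=n^{-\kappa/3}$. From (A.1) and $\kappa m\le3$,
$$
\Gamma J^4\delta\le Cn^{-5\kappa/14},\qquad\Gamma(J^2\delta)^{m+1}\le\delta(\Gamma J^4\delta)^m,\qquad\delta\chi^m\ge cn^{-3/2}.
$$
Hence both $\Gamma J^4\delta/\chi$ and $\Gamma\|e\|_\infty/(\delta\chi^m)$ tend to zero at a polynomial rate.

We claim that, for large $n$, each vertex at level $t\le m$ satisfies
$$
\mathbb E|\hat\xi_f|_\infty^2\le4\delta^2,\qquad|\mathbb E\hat\xi_f-\xi_0|_\infty\le\delta\chi^t,\qquad\operatorname{Var}\ell(\hat\xi_f)\le\frac{\Gamma^4}{N\rho}. \tag{C.3}
$$
The last bound is for all linear $\ell$ with $|\ell(\xi)|\le|\xi|_2$.

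The claim holds for the zero children at level $0$. Suppose it holds for the children of $f$. They use disjoint sets of dyads and are therefore independent. By multilinearity,
$$
\mathbb E\hat R_f=R(\mathbb E\hat\xi_{f_1},\dots,\mathbb E\hat\xi_{f_m}).
$$
Independence and (A.6) give the first bound below. Replacing one argument at a time gives the second:
$$
\|R_0\|_\infty+(\mathbb E\|\hat R_f\|_\infty^2)^{1/2}\le CJ^4\delta^2,\qquad\|\mathbb E\hat R_f-R_0\|_\infty\le CJ^4\delta\cdot\delta\chi^{t-1}.
$$
Substituting in (C.2) and using Lemma 5(a) and (b) proves the first two parts of (C.3).

For the third part, hold all children but the $l$th fixed. Then $\ell(\Lambda_fQ_k)$ is linear in $\xi_l$. By (A.6) and Lemmas 3 and 5(a), its absolute value is at most
$$
C\Gamma J^{2k}\,|\xi_l|_2\prod_{l'\le k,\ l'\ne l}|\hat\xi_{f_{l'}}|_\infty .
$$
The Efron–Stein inequality bounds the variance by the sum over $l$ of the expected variances given the other children. The induction hypothesis therefore yields
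$$
\operatorname{Var}\ell(\Lambda_f\hat R_f)\le C\sum_{k=2}^m(\Gamma J^{2k}\delta^{k-1})^2\frac{\Gamma^4}{N\rho}\le\frac{C\Gamma^{12}}{D}\cdot\frac1{N\rho}=o\Big(\frac1{N\rho}\Big). \tag{C.4}
$$
Together with Lemma 5(c), this completes the induction.

At the root, the last term of (C.2) has mean at most $\delta\chi^m$. Since $\kappa m\ge2$,
$$
\sqrt{N\rho}\,\delta\chi^m\le\Gamma^2n^{-1/6}\to0.
$$
The variance of each of its $u$-coordinates is negligible by (C.4). Hence $\hat\theta-\theta_0$ equals the $u$-component of $\Lambda_o\varepsilon$, up to $o_p((N\rho)^{-1/2})$.

**Step 2: the sample information.** Write $\langle y,y'\rangle=(N\tau_o)^{-1}\sum_{ij\in o}\tilde\omega_{ij}y_{ij}y'_{ij}$. For a unit vector $u$, let $\xi_u$ minimize $\langle L\xi,L\xi\rangle$ among increments with last component $u$. By linearity, $L\xi_u=\hat\psi^\top u$ for a vector-valued array $\hat\psi$. Put $\hat{\mathrm I}=\langle\hat\psi,\hat\psi^\top\rangle$. The Frisch–Waugh–Lovell theorem and Step 1 give
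$$
\hat\theta-\theta_0=\hat{\mathrm I}^{-1}\langle\hat\psi,\varepsilon\rangle+o_p((N\rho)^{-1/2}),\qquad\hat{\mathrm V}=(N\tau_o\rho\,\hat{\mathrm I})^{-1}. \tag{C.5}
$$
Taking $a=0$ and $h=0$ shows that $\hat{\mathrm I}$ is bounded. Lemma 4 then gives $|\xi_u|_2\le C\Gamma$. The normal equations for the $a_i$ give (B.2) with $y=0$, so $\max|\hat\psi_{ij}|\le C\Gamma$.

In the rest of this step, probabilities are unconditional. Write $\psi_u=\psi^\top u$ and $\hat\psi_u=\hat\psi^\top u$. Let $\langle\cdot,\cdot\rangle_0$ use $\omega$ in place of $\tilde\omega$. Orthogonality to $\mathcal T$ means that
$$
\mathbb E[\omega\psi_u\,\partial_1p\mid Z_1]=0,\qquad\mathbb E[\omega\psi_u\,h(S_{12})]=0 .
$$
Given $Z_i$, the terms involving different partners $j$ are independent. The first identity and the Cauchy–Schwarz inequality therefore give
$$
\sup_{|a|_2\le1}|\langle\psi_u,L^0(a,0,0)\rangle_0|=O_p(n^{-1/2}).
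$$

For $h$, take an Auerbach basis of $\mathcal H$, that is, a basis of unit vectors in which every coordinate of $h$ is at most $\|h\|$ in absolute value. It has $O(J^3)$ elements. Each contributes a centered dyadic average with variance $O(1/n)$. So
$$
\sup_{\|h\|\le1}|\langle\psi_u,L^0(0,h,0)\rangle_0|=O_p(J^3n^{-1/2}).
$$
Combining these bounds with (A.4) and (A.5) gives
$$
\langle\psi_u,\hat\psi_u\rangle=\langle\psi_u,\partial_3p\cdot U^\top u\rangle_0+O_p\big(\Gamma J^3n^{-1/2}+\Gamma J^4\delta\big)=u^\top\mathrm Iu+o_p(1). \tag{C.6}
$$

Let $\psi^*=\psi_u\mathbf 1\{|\psi_u|\le\Gamma^2\}$. Since $\mathbb E|\psi_u-\psi^*|\le C\Gamma^{-2}$ and $|\hat\psi_u|\le C\Gamma$, we also have $\langle\psi^*,\hat\psi_u\rangle=u^\top\mathrm Iu+o_p(1)$. The average $\langle\psi^*,\psi^*\rangle_0$ has mean at most $u^\top\mathrm Iu$ and variance $O(\Gamma^4/n)$. Therefore
$$
u^\top\hat{\mathrm I}u\ge2\langle\psi^*,\hat\psi_u\rangle-\langle\psi^*,\psi^*\rangle\ge u^\top\mathrm Iu-o_p(1).
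$$
Both matrices are bounded, so a finite net of unit vectors gives $\hat{\mathrm I}\succeq\mathrm I-o_p(1)$. By Theorem 2, the smallest eigenvalue of $\hat{\mathrm I}$ is at least $c$ w.p.a.1.

**Step 3: part (a).** The inequality for $\hat{\mathrm V}$ follows from Step 2. By (C.5),
$$
\hat{\mathrm V}^{-1/2}(\hat\theta-\theta_0)=(N\tau_o\rho)^{-1/2}\,\hat{\mathrm I}^{-1/2}\sum_{ij\in o}\tilde\omega_{ij}\hat\psi_{ij}\{Y_{ij}-\rho p(S_{ij})\}+o_p(1).
$$
Under the conditioning of Step 1, the normalized summands are independent, centered, and bounded by $C\Gamma(N\rho)^{-1/2}\to0$. Their total variance tends to the identity, because $\tilde\omega/\omega\to1$ uniformly. Lindeberg's theorem proves (a).

**Step 4: part (b).** Now $\omega$ converges uniformly, so $\psi$ converges in $L^2$ and $\mathrm I\to\mathrm I_0$. Elements with polynomial $h$ and bounded $a$ are dense in $\mathcal T$. For such an element, put $k(\alpha)=h(\alpha,\alpha,0)$ and replace $(h,a)$ by
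$$
\big(h-\partial_1p\cdot k(\alpha_1)-\partial_2p\cdot k(\alpha_2),\ \ a+k\big).
$$
The element is unchanged. The new $h$ is continuous and vanishes at $(\alpha,\alpha,0)$, because $\partial_1p+\partial_2p=1$ there. By Weierstrass's theorem and the correction used for $p^J$, it is a uniform limit of symmetric polynomials that vanish there too.

Each such polynomial belongs to $\mathcal H$ for large $n$. Use it, with $a_i=a(Z_i)$, as a candidate in the definition of $\xi_u$. The law of large numbers and (A.5) then give $u^\top\hat{\mathrm I}u\le u^\top\mathrm I_0u+o_p(1)$. With Step 2, $\hat{\mathrm I}\stackrel p\to\mathrm I_0$.

The law of large numbers also gives $\langle\psi_u,\psi_u\rangle\stackrel p\to u^\top\mathrm I_0u$. By (C.6), $\|\hat\psi_u-\psi_u\|_o\stackrel p\to0$. In $\sqrt{N\rho}\langle\hat\psi,\varepsilon\rangle$, replacing $\tilde\omega\hat\psi$ by $\omega\psi$ therefore adds a centered term with conditional variance $o_p(1)$. Including the dyads outside the root fold then adds a centered term with variance $O(1/\log n)$. This proves the expansion in (b), and normality follows from (a).

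**Step 5: part (c).** Consider the larger experiment in which the unperturbed types are also observed. Their law does not depend on $t$. Under (4), the linking probability is $\rho\{p+t^\top\dot p+O(|t|^2)\}$ uniformly, where
$$
\dot p=\partial_3p\cdot U+h+\partial_1p\cdot a(Z_1)+\partial_2p\cdot a(Z_2)
$$
is bounded. A second-order expansion of the Bernoulli log-likelihood ratio gives
$$
\frac{u^\top}{\sqrt{N\rho}}\sum_{i<j}\omega_{ij}\dot p_{ij}\{Y_{ij}-\rho p(S_{ij})\}-\tfrac12u^\top\mathbb E[\omega\dot p\dot p^\top]u+o_p(1).
$$
The experiment is thus locally asymptotically normal. Since $\mathbb E[\omega\psi\dot p^\top]=\mathrm I$, part (b) and Le Cam's third lemma show that $\hat\theta$ is regular.

By the convolution theorem (van der Vaart, 1998, Chapter 8), the limit law of any regular estimator is a convolution with $\mathcal N(0,(\lim\mathbb E[\omega\dot p\dot p^\top])^{-1})$. The directions in (4) are dense in $\mathcal T$, so $\dot p$ can be taken arbitrarily close to the limit of $\psi$. This proves (c). ∎

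### C.4 Proof of Theorem 4

Choose $\epsilon\in(0,1/4)$ with $\kappa(s-1)/2+(s+1)\epsilon<1/2$, and an integer $k>1/\epsilon$. Set
$$
H=\lceil n^\epsilon\sqrt D\rceil,\qquad\Delta=32n^\epsilon(N\rho)^{-1/2},\qquad p_0(a,a',t)=3+a+a'+t .
$$
Then $\Delta H^s\to0$. In every model below, $X_i$ is uniformly distributed.

*A quadrature rule.* For an integer $r$ and $\phi\in[0,1)$, put $x_l=(l+\phi)/r$ for $0\le l<r$. If $r$ is large enough, depending only on $k$, there are weights $\nu_l(\phi)\in[1/(2r),2/r]$ such that
$$
\sum_l\nu_l(\phi)\,x_l^j=\frac1{j+1},\qquad0\le j<k .
$$
To see this, take $\nu_l=P(x_l)/r$ for a polynomial $P$ of degree below $k$. As $r\to\infty$, the linear system for $P$ converges, uniformly in $\phi$, to an invertible system whose solution is $P\equiv1$. Fix such an $r$.

*Model A.* Given $G_i=g$, draw $\phi_i$ with density $1+(g/2)\cos2\pi\phi$. Draw $l_i$ with probabilities $\nu_l(\phi_i)$, and draw $j_i$ uniformly from $\{0,\dots,H-1\}$. Set
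$$
\alpha_i=\frac{j_i+(l_i+\phi_i)/r}{H}.
$$
The density of $\alpha_i$ given $X_i$ lies in $[1/4,3]$. Let $\sigma(a)=\cos(2\pi Hra)$. Then $\sigma_i:=\sigma(\alpha_i)=\cos2\pi\phi_i$, and $\mathbb E[\sigma_i\mid X_i]=G_i/4$. Take $\theta_0=0$ and $p=p_0+\Delta\sigma(a)\sigma(a')$.

*Model B.* Let $\alpha_i$ be uniform and independent of $X_i$. Take $\theta_0=-\Delta/8$ and $p=p_0+\Delta/16$.

Since $\Delta H^s\to0$, both models satisfy Assumptions 1–4 for large $n$. With $p^*_{ij}=3+\alpha_i+\alpha_j+|V_i-V_j|$, their linking probabilities are
$$
\text{A: }\ \rho(p^*_{ij}+\Delta\sigma_i\sigma_j),\qquad\qquad\text{B: }\ \rho(p^*_{ij}+\Delta G_iG_j/16).
$$
Define an intermediate Model C. It has the linking probabilities of A, with $\sigma_i=\cos2\pi\phi_i$, but $\alpha_i$ is uniform and independent of $(X_i,\phi_i)$.

*A is close to C.* Change the law of $\alpha_i$ for one agent at a time. Condition on all the $X_j$ and $\phi_j$ and on the other fixed effects. Only the links of $i$ are affected. Their probabilities $P_j\in[\rho,3/4]$ are affine in $\alpha_i$, with slope $\rho$. The $k$th derivative of their joint mass function, divided by that function, is
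$$
k!\sum_{|B|=k}\ \prod_{j\in B}\frac{\rho(Y_{ij}-P_j)}{P_j(1-P_j)}.
$$
The summands are orthogonal, so the derivative has $\ell_1$-norm at most $CD^{k/2}$.

On each of the $H$ subintervals, the two laws of $\alpha_i$ have the same moments of orders below $k$. By Taylor's theorem, each change costs at most $C(\sqrt D/H)^k=o(1/n)$ in total variation. The laws of the data under A and C are thus at distance $o(1)$.

*C is close to B.* Condition on $(\alpha,X)$, whose law is the same in both models. Let $z_{ij}=\sigma_i\sigma_j-G_iG_j/16$, and define $z'_{ij}$ from a conditionally independent copy $\sigma'$. The likelihood ratio of C to B has second moment
$$
\mathbb E\prod_{i<j}(1+\rho\Delta^2c_{ij}z_{ij}z'_{ij})\le\mathbb Ee^{\Psi},\qquad\Psi=\rho\Delta^2\sum_{i<j}c_{ij}z_{ij}z'_{ij},
$$
where the $c_{ij}\in[0,C]$ depend only on $(\alpha,X)$.

We have $\mathbb E\Psi=0$. Changing one of the $n$ independent pairs $(\sigma_i,\sigma_i')$ changes $\Psi$ by at most $CD\Delta^2\le Cn^{2\epsilon-1}$. The bounded differences inequality gives $\mathbb Ee^\Psi\le\exp(Cn^{4\epsilon-1})\to1$.

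Thus A and B are at total variation distance $o(1)$, while their values of $\theta_0$ differ by $4n^\epsilon(N\rho)^{-1/2}$. Le Cam's two-point argument completes the proof. ∎

### C.5 Proof of Theorem 5

*Moments.* Let $\bar p=p/\mathbb Ep(S_{12})$ and $\bar\mu(z)=\mathbb E[\bar p(S_{12})\mid Z_1=z]$. For integers $k,l\ge0$ and $\varphi$ in a countable dense set of continuous functions, consider
$$
\mathbb E\big[\bar p(S_{12})\,\bar\mu(Z_1)^k\,\bar\mu(Z_2)^l\,\varphi(X_1,X_2)\big].
$$
Enumerate these moments as $\mathsf m_1,\mathsf m_2,\dots$.

To estimate one, sum $\varphi(X_i,X_j)$ over all labeled double stars. These consist of a link $ij$, together with $k$ further neighbors of $i$ and $l$ further neighbors of $j$, all distinct. Divide the sum by $n^{k+l+2}\hat\rho^{\,k+l+1}$, where $\hat\rho$ is the observed link density.

Two double stars that share $v\ge1$ agents share $e\le v-1$ links. With $\rho$ in place of $\hat\rho$, such pairs contribute $O(n^{-v}\rho^{-e})=O(1/n)$ to the variance. The same calculation gives $\hat\rho/\rho\stackrel p\to\mathbb Ep(S_{12})$. Each estimate $\hat{\mathsf m}_r$ is therefore consistent.

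*The estimator.* Minimize $\sum_r2^{-r}\min(1,|\hat{\mathsf m}_r-\mathsf m_r|)$ over all models with:

- a type density between $1/M$ and $M$;
- a link in the $C^1$-closure of those allowed by Assumption 2;
- a coefficient $|\theta|\le M$ whose index stays in $\mathbb I$.

This set is compact when densities carry the weak-$*$ topology, and each moment is continuous on it. Consistency follows once we show that the moments determine $\theta_0$.

*Identification.* Suppose a starred model has the same moments as the true one. By the Stone–Weierstrass theorem, the two models give the same $\bar p$-weighted law to $(\bar\mu(Z_1),X_1,\bar\mu(Z_2),X_2)$. Its first marginal is the law of $(\bar\mu(Z_1),X_1)$, weighted by $\bar\mu>0$. Hence the unweighted laws agree, and so do the weights $\bar p$ as functions of these four variables.

In each model, $\bar\mu$ is continuous and strictly increasing in the fixed effect. Equality of the supports gives increasing bijections $g(\cdot,x)$ of $[0,1]$ with $\bar\mu^*(g(a,x),x)=\bar\mu(a,x)$. By continuity,
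$$
\bar p\big(a,a',w(x,x')^\top\beta_0\big)=\bar p^*\big(g(a,x),g(a',x'),w(x,x')^\top\beta^*\big)
$$
everywhere. Setting $(a',x')=(a,x)$ shows that $g$ does not depend on $x$. Since $\bar p^*$ is strictly monotone in the index, two pairs with equal true indices have equal starred indices. Lemma 2 with $u=\theta^*-\theta_0$ gives $\theta^*=\theta_0$. ∎

### C.6 Proof of Corollary 1

By (A.4) and (C.1),
$$
\mathcal K_n=\max_{i\ne j}|\alpha_i\alpha_j\,\partial_1\partial_2\log p(S_{ij})|+O_p(J^6\delta),
$$
and $J^6\delta=o(1/\log n)$. Under NTU, the mixed derivative vanishes. Under TU, it equals $(\log F)''$ times a positive factor that comes from relabeling the fixed effects. If it is nonzero somewhere on $\mathbb S$, continuity and Lemma 3 bound the maximum away from zero w.p.a.1. ∎
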